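\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
{\theoremstyle{remark}\newtheorem{remark}{Remark}}
\numberwithin{equation}{section}
\newcommand\bbR{\mathbb{R}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cL{\mathcal{L}}
\newcommand\cK{\mathcal{K}}
\newcommand\cE{\mathcal{E}}
\newcommand\cS{\mathcal{S}}
\newcommand\tL{\tilde\Lambda}
\newcommand\tD{\tilde D}
\newcommand\tP{\tilde\Pi}
\newcommand\tx{\tilde\xi}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\dn[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand\cn[1]{[\![#1]\!]}

\title{Convergence of Grad's Moment Method through Shock Waves,
  Uniformly in the Knudsen Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
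\maketitle

\begin{abstract}
We prove that Hermite moment systems converge to the hard-sphere Boltzmann
equation for planar flows of small total variation, for all times and
uniformly in the Knudsen number $\tau$. Shocks may form and interact. With
moments up to degree $M$, the $L^1$ error at time $t$ is at most
$C\delta(\tau+t)\exp(-cM^{1/4})$, where $\delta$ measures the variation of the
data. An order $M\sim\log^4(1/\tau)$ suffices for pointwise accuracy of any
prescribed power of $\tau$, also inside the shock layers. For the expansion
about a fixed Maxwellian, the smallness required of $\delta$ does not depend
on $M$. For the globally hyperbolic regularization of Cai, Fan and Li, the
same rate holds when $\delta$ is below a negative power of $M$. The proof
rests on an $L^1$ stability estimate that is uniform in time and in the order.
\end{abstract}

\section{Introduction}
Grad's method \cite{Grad} replaces the Boltzmann equation by a hierarchy of
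first order systems for finitely many moments. It is meant to cover the range
between gas dynamics and kinetic theory with a small number of unknowns. Cai,
Fan and Li \cite{CFL1,CFL2} removed a basic obstacle by making the systems of
all orders globally hyperbolic. In \cite{CFL1} they also voiced the
expectation of spectral convergence in the order, and supported it by shock
tube computations at two Knudsen numbers.

Whether a moment hierarchy converges on such flows, at a rate which does not
deteriorate in the continuum limit, is the subject of this paper. Convergence
is known for linear kinetic equations \cite{SZ,SGT}, while strong temperature
variations can make Grad's expansion diverge \cite{CT}. The nonlinear
difficulty is stability. Once a shock layer has formed, gradients are of size
$1/\tau$, and the energy method amplifies the truncation error by
$\exp(Ct/\tau)$. The analyses of the Boltzmann equation with shocks in
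\cite{Yu,HWWY,CKK} are built around a given wave pattern. For general data of
small variation, uniform $L^1$ stability was obtained by Bianchini and Bressan
\cite{BB} for artificial viscosity and by Bianchini \cite{Bi} for the Jin--Xin
model; see also the survey \cite{Br}, and \cite{CKV} for an $L^2$ approach to
the barotropic Navier--Stokes equations.

We show that the truncation error is amplified only by a constant, which is
independent of $t$, $\tau$ and $M$. We also show that the Boltzmann solution
stays in a fixed Gevrey class in velocity for all times. Together these give
\[
 \|F_M(t)-F(t)\|_{L^1}\leq C\delta\,(\tau+t)\exp(-cM^{1/4}),
\]
with no assumption on the regularity or the wave pattern of the underlying
Euler flow. We treat both the expansion in a fixed frame and the regularized
systems of \cite{CFL1,CFL2}, whose frame follows the gas.

The stability proof uses three functionals which are not ours: Glimm's
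potential for transversal waves \cite{Glimm}, and the length and area
functionals of Bianchini and Bressan \cite{BB}. The principle that all error
terms must vanish on travelling waves is also taken from \cite{BB}. There the
wave strengths solve scalar parabolic equations with a maximum principle. This
is not available for moment systems. We replace each wave strength by a vector
in $\ell^2$ which records, roughly, all its derivatives. These vectors decouple
exactly at the linear level, and their norms satisfy a one-sided inequality
although the equations are dispersive.

Section \ref{sec:model} introduces the equations. Section \ref{sec:conv}
states the convergence theorems and reduces them to a stability theorem and a
regularity lemma. These are proved in Sections \ref{sec:stab} and
\ref{sec:reg}. Section \ref{sec:end} comments on the scope of the results.

\section{Moment systems for the Boltzmann equation}\label{sec:model}

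\subsection{The Boltzmann equation}
Let $x\in\bbR$ and $v\in\bbR^3$. We consider solutions of
\begin{equation}\label{eq:B}
 \partial_tF+v_1\partial_xF=\tau^{-1}\mathcal Q(F,F)
\end{equation}
which are axisymmetric, that is, invariant under rotations about the
$v_1$-axis. Here $\mathcal Q$ is the symmetrized hard-sphere operator. Let
$\cM_0$ be the standard Gaussian, put $\phi=\sqrt{\cM_0}$ and
$F=\phi(\phi+f)$, and define
\[
 \Gamma(f,g)=\phi^{-1}\mathcal Q(\phi f,\phi g),\qquad
 Q_B(f)=\Gamma(\phi+f,\phi+f),\qquad L=-2\Gamma(\phi,\cdot).
\]
Write $|h|_k=\|\langle v\rangle^{k/2}h\|_{L^2_v}$ for $k=0,\pm1$. Let $\pi$ be
the orthogonal projection onto $\ker L$, and $h^\perp=h-\pi h$. The operator
$L$ is symmetric, and the following bounds are classical \cite{CIP,Guo}:
\begin{equation}\label{eq:facts}
\begin{gathered}
 \ip{Lh}{h}\gtrsim|h^\perp|_1^2,\qquad |v_1h|_{-1}+|Lh|_{-1}\lesssim|h|_1,\\
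 |\Gamma(f,g)|_{-1}\lesssim|f|_0|g|_1+|f|_1|g|_0,\qquad
 |\Gamma(f,g)|_0\lesssim|\langle v\rangle f|_0|\langle v\rangle g|_0 .
\end{gathered}
\end{equation}
The axisymmetric part of $\ker L$ is
$N=\mathrm{span}\{\phi,v_1\phi,|v|^2\phi\}$. On $N$ the operator $\pi v_1$ has
the eigenvalues $\lambda_j=-\sqrt{5/3},\,0,\,\sqrt{5/3}$. Its orthonormal
eigenvectors $e_j$ satisfy $(v_1e_j)^\perp\ne0$. We parametrize the
Maxwellians near $\cM_0$ by their conserved quantities $m\in N$:
$\cM_m=\phi(\phi+\bar f(m))$, with $\pi\bar f(m)=m$.

Differentiation of $F$ in $v_i$ corresponds to $b_i=\partial_{v_i}-v_i/2$.
Since $\mathcal Q$ commutes with translations,
\begin{equation}\label{eq:leibniz}
 b_i\Gamma(f,g)=\Gamma(b_if,g)+\Gamma(f,b_ig).
\end{equation}
Cauchy's estimates give
$|b^\beta\partial_m^k\bar f(m)|_1\leq C_k^{|\beta|+1}\beta!$ for small $m$.

Let $\mathcal N$ multiply each Hermite function by its degree, and let
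$|h|_{\cH^k}=|(1+\mathcal N)^{k/2}h|_0$. The $-b_i$ are the creation
operators, so $\sum b_i^*b_i=\mathcal N+3$ and
\begin{equation}\label{eq:hermite}
 |h|_{\cH^k}\leq C^k\max_{|\beta|=k}|b^\beta h|_0,\qquad
 |\langle v\rangle h|_0\lesssim|h|_{\cH^1}.
\end{equation}
By \eqref{eq:facts} and \eqref{eq:leibniz}, $v_1$ and $\Gamma$ are bounded
from $\cH^{k+1}$ to $\cH^k$.

\subsection{The moment systems}
Let $M\geq3$. Let $P_M$ be the orthogonal projection onto the Hermite functions
of degree at most $M$, and let $X_M$ be the axisymmetric part of its range.
The \emph{system in a fixed frame} has the unknown $U(t,x)\in X_M$ and reads
\begin{equation}\label{eq:fixed}
 U_t+P_Mv_1U_x=\tau^{-1}P_MQ_B(f_M),\qquad f_M=U+(I-P_M)\bar f(\pi U).
\end{equation}
This is the Hermite spectral method (see, e.g., \cite{HCW}), except that in
the collision term the discarded coefficients take their local Maxwellian
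values. The modification is in the spirit of \cite{FPR}. It makes the
equilibria and the Euler fluxes exact.

Now let $\rho,u,\theta$ be the density, velocity and temperature of $\cM_m$.
Put
\[
 (T_mh)(v)=\rho\theta^{-3/2}(\phi h)\big((v-u)/\sqrt\theta\big),\qquad
 P^m=T_mP_MT_m^{-1}.
\]
Grad's ansatz is $F_M=T_m(\phi+g)$ with $g\in X_M$ and $\pi g=0$. The
\emph{regularized system} of \cite{CFL1,CFL2}, in the operator form of
\cite{FKLLT}, is
\begin{equation}\label{eq:HME}
 P^m\big(\partial_tF_M+v_1P^m\partial_xF_M
 -\tau^{-1}\mathcal Q(F_M,F_M)\big)=0.
\end{equation}

We call data \emph{smooth} if all their $x$-derivatives are bounded in every
$\cH^k$. We use the standard local theory without further comment: a smooth
solution near equilibrium is unique, and continues smoothly as long as it
stays small in a uniformly local Sobolev norm. See \cite{Kato} for the moment
systems and the energy method of \cite{Guo} for \eqref{eq:B}.

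\section{Convergence of the moment systems}\label{sec:conv}
We measure the data in the norm
\[
 \|h\|_\tau=\sum_{j\geq0}\sum_{\beta}\frac{\tau^j}{(j+|\beta|)!\,\beta!}
 \int|\partial_x^jb^\beta h|_0\dd x .
\]
For an axisymmetric $f_0$ we assume
\begin{equation}\label{eq:data}
 f_0(-\infty)=\bar f(m_-),\qquad
 \delta:=\|\partial_xf_0\|_\tau+\tau^{-1}\|Q_B(f_0)\|_\tau,\qquad
 |m_-|+\delta\leq\delta_* .
\end{equation}
The main results are the following.

\begin{theorem}\label{thm:fixed}
There are absolute constants $\delta_*,c,C>0$ with the following property.
Let $\tau>0$ and $M\geq3$, and assume \eqref{eq:data}. Then \eqref{eq:B} with
data $f_0$ and \eqref{eq:fixed} with data $P_Mf_0$ have global smooth
solutions, and for all $t\geq0$
\begin{equation}\label{eq:main}
 \int|f_M-f|_1\dd x+\tau\sup_x|f_M-f|_1
 \leq C\delta\,(\tau+t)\exp(-cM^{1/4}).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:HME}
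Fix $m_-$ with $|m_-|\leq\delta_*/2$ and with temperature greater than $1$.
There are $k_0,c,C>0$ with the following property. Let $\tau>0$ and $M\geq3$,
and assume \eqref{eq:data} with $\delta\leq cM^{-k_0}$. Then \eqref{eq:HME}
with data $P^{\pi f_0}F_0$ has a global smooth solution, and \eqref{eq:main}
holds with $\|F_M-F\|_{L^1_v}$ in place of $|f_M-f|_1$.
\end{theorem}

The condition on the temperature only says that the Gaussian which weights
the data is slightly colder than the gas.

\begin{corollary}
Let $T\geq\tau$ and $0<\varepsilon<1/2$. In either theorem, if
$M\geq C\log^4(T/\tau\varepsilon)$, then the error is at most $\varepsilon$ at
every point of $[0,T]\times\bbR$.
\end{corollary}

\begin{remark}
Let $m_0$ be any function of small total variation with $m_0(-\infty)=m_-$,
for instance a shock tube datum. Let $\varphi$ be the Gaussian mollifier of
width $\tau$. Then $f_0=\varphi*\bar f(m_0)$ satisfies \eqref{eq:data} with
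$\delta\lesssim\mathrm{TV}(m_0)$, uniformly in $\tau$. For $\partial_xf_0$
this follows from $\tau^j\|\varphi^{(j)}\|_{L^1}\leq C^j\sqrt{j!}$. For the
collision term use
\[
 Q_B(f_0)(x)=-\tfrac12\iint\varphi(x-y)\varphi(x-y')\Gamma(h,h)\dd y\dd y',
 \quad h=\bar f(m_0(y))-\bar f(m_0(y')).
\]
Also, a local Maxwellian which satisfies \eqref{eq:data} for $\tau=1$ does so
for all $\tau\leq1$.
\end{remark}

All statements are invariant under $(t,x)\mapsto(t/\tau,x/\tau)$, so from now
on $\tau=1$. The proofs need two ingredients. The first concerns the following
class of systems.

\begin{definition}
A system $U_t+A(U)U_x=Q(U)$ on $X_M$ is \emph{admissible} if
\begin{enumerate}
\item $A(0)=P_Mv_1$, $Q'(0)=-P_ML$ and $\pi Q\equiv0$;
\item there are equilibria $\bar U(m)$, with $Q(\bar U(m))=0$,
 $\pi\bar U(m)=m$ and $\bar U(0)=0$;
\item there is a symmetric $A_0(U)$, with $A_0(0)=I$, such that $A_0A$ is
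 symmetric;
\item on balls of fixed radius, the derivatives up to order $20$ of the
 following maps are bounded: $A(U)Z$ and $Q(U)$, from $|\cdot|_1$ to
 $|\cdot|_{-1}$ and from $\cH^{k+1}$ to $\cH^k$ for $k\leq10$; $A_0(U)$, as an
 operator in $|\cdot|_0$ and in $|\cdot|_1$; and $\bar U(m)$, in $\cH^{11}$.
\end{enumerate}
On $X_M$, $|\cdot|_{-1}$ means the norm dual to $|\cdot|_1$.
\end{definition}

The systems \eqref{eq:fixed} are admissible with bounds independent of $M$,
with $A_0=I$ and $\bar U=P_M\bar f$. So is the Boltzmann equation, which we
include as the case $M=\infty$. Put
$\dn h=\sum_{j\leq10}\int|\partial_x^jh|_{\cH^{10}}\dd x$ and
$\nabla=(\partial_t,\partial_x)$.

\begin{theorem}\label{thm:stab}
There are $\delta_0,C>0$, depending only on the bounds in the definition, with
the following property. If $U_0$ is smooth and
\begin{equation}\label{eq:small}
 \sup_x|U_0|_{\cH^{10}}+\dn{\partial_xU_0}+\dn{Q(U_0)}\leq\delta_0,
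\end{equation}
then the solution $U$ is global. Every smooth solution $Z$ of the equation
linearized about $U$ satisfies, for all $t\geq0$,
\[
 \int\sup_{|x'-x|\leq1,\ (t-1)_+\leq t'\leq t}
 \big(|Z|_1+|\nabla Z|_1\big)(t',x')\dd x\leq C\dn{Z(0)}.
\]
\end{theorem}

\begin{lemma}\label{lem:reg}
Assume \eqref{eq:data}, and let $h=f_x$ or $h=f-\bar f(\pi f)$. For every $j$
there is $C_j$ such that
\[
 \sup_{t\geq0}\int|\partial_x^jb^\beta h|_0\dd x
 \leq\delta\,C_j^{|\beta|+1}(|\beta|!)^2\qquad\text{for all }\beta .
\]
\end{lemma}

By \eqref{eq:hermite}, the lemma bounds $\partial_x^j(I-P_M)h$ in
$L^1(\cH^k)$ by $\delta C^{n+1}(n!)^2M^{(k-n)/2}$ for each $n\geq k$. Take $n$
to be a small multiple of $M^{1/4}$. For fixed $j$ and $k$ we get
\begin{equation}\label{eq:tail}
 \int|\partial_x^j(I-P_M)h|_{\cH^k}\dd x\lesssim\delta\varepsilon_M,
 \qquad\varepsilon_M=\exp(-cM^{1/4}).
\end{equation}

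\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Theorem \ref{thm:stab} gives the global solution $f$. Let
$g=f-\bar f(\pi f)$ and $V=P_Mf$. Then $V$ solves \eqref{eq:fixed} with the
residual
\[
 G=-P_Mv_1(I-P_M)f_x+P_M\big[Q_B(f)-Q_B(f-(I-P_M)g)\big],
\]
and $\dn{G(t)}\lesssim\delta\varepsilon_M$ by \eqref{eq:tail}. The collision
term of $V$ is $P_MQ_B(\bar f(\pi f)+P_Mg)$, which vanishes when $g=0$. Hence,
by Lemma \ref{lem:reg}, $V(t')$ satisfies \eqref{eq:small} for every $t'$ if
$\delta_*$ is small. Let $\mathsf S_t$ be the flow of the moment system.
Differentiating $\mathsf S_{t-t'}V(t')$ in $t'$ gives
\begin{equation}\label{eq:duhamel}
 V(t)-\mathsf S_tV(0)=\int_0^t\mathsf S'_{t-t'}(V(t'))\,G(t')\dd t'.
\end{equation}
By Theorem \ref{thm:stab}, $U-V$ is $O(\delta t\varepsilon_M)$ in $L^1$ and in
$L^\infty$. Finally,
\[
 f_M-f=U-V+(I-P_M)\big(\bar f(\pi U)-\bar f(\pi V)\big)-(I-P_M)g,
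\]
and \eqref{eq:main} follows from \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HME}]
Let $m=\pi f$ and write $F=T_m(\phi+\hat g)$. For any derivative $\partial$,
\[
 \partial(T_mh)=T_m\big(\partial h+X(\partial m)h\big),\qquad
 X(\partial m)=\frac{\partial\rho}{\rho}-\frac{\partial u}{\sqrt\theta}\,b_1
 -\frac{\partial\theta}{2\theta}\sum_ib_iv_i .
\]
The operator $X$ loses two orders in the scale $\cH^k$. It raises the Hermite
degree by at most two and never lowers it. Since $|m-m_-|\lesssim\delta$, the
condition on the temperature gives $\cM_0\lesssim\cM_m$. Moreover
$b^\beta T_m^{-1}=\theta^{|\beta|/2}T_m^{-1}\partial_v^\beta$. So the bounds
of Lemma \ref{lem:reg} for $f-\bar f(m)$ carry over to $\hat g$, and
\eqref{eq:tail} holds for $h=\hat g$.

After a Galilean transformation and a change of units we may assume $m_-=0$.
In the unknown $U=m+g\in X_M$, the system \eqref{eq:HME} reads
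\[
 \mathbf D(U)U_t+(u+\sqrt\theta P_Mv_1)\mathbf D(U)U_x
 =\rho\sqrt\theta\,P_MQ_B(g),
\]
where $\mathbf D(U)\dot U=\dot g+P_MX(\dot m)(\phi+g)$. We have
$\mathbf D(0)=I$, and $\mathbf D(U)$ is the identity on $N^\perp$. So the
first three conditions of admissibility hold, with $\bar U(m)=m$ and
$A_0=\mathbf D^*\mathbf D$. On $X_M$ all the norms in the fourth condition are
equivalent up to powers of $M$. Thus the nonlinear terms and their derivatives
are $O(M^C)$ on a ball of radius $M^{-C}$. It follows that, for a fixed large
$k$, the system for $M^kU$ is admissible with bounds independent of $M$.

Let $V=m+P_M\hat g$, where $m$ again belongs to the Boltzmann solution. Apply
$P_MT_m^{-1}$ to \eqref{eq:B}. The residual $G$ of $V$ is then given by
\begin{align*}
 \mathbf D(V)G={}&-\sqrt\theta\,P_Mv_1(I-P_M)
 \big(\hat g_x+X(m_x)(I-P_{M-2})\hat g\big)\\
 &+\rho\sqrt\theta\,P_M\big[Q_B(\hat g)-Q_B(P_M\hat g)\big].
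\end{align*}
Hence $\dn G\lesssim\delta M^C\varepsilon_M$. If $\delta\leq cM^{-k_0}$ with
$k_0$ large, then $M^kV(t')$ satisfies \eqref{eq:small} for all $t'$, and we
can use \eqref{eq:duhamel} as before. The map $U\mapsto T_m(\phi+g)\in L^1_v$
has Lipschitz constant $O(M^C)$, and $F$ differs from the image of $V$ by
$T_m(I-P_M)\hat g$. The powers of $M$ are absorbed by decreasing $c$.
\end{proof}

\section{Stability of the moment systems}\label{sec:stab}
This section proves Theorem \ref{thm:stab}. We write $L$ for $P_ML$, and
$|\cdot|$ for both $|\cdot|_1$ and the norm of $\ell^2$. Small constants are
chosen in the order $r,\kappa,a,1/C_0,\epsilon,\delta,\delta_0$. In this
section $\delta$ denotes such a constant, not the quantity in
\eqref{eq:data}. Implicit constants never depend on $\delta$, $\delta_0$, $M$
or the length of the time interval.

\subsection{Energy estimates in a window}
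For $p=(t,x)$ let $|p|=|t|+|x|$. The \emph{window} at $p$ with rate $a\leq1$
is the weight $\omega(p')=e^{-a|p-p'|}\mathbf 1_{t'\leq t}$. Put
\[
 \|Z\|_{a,p}^2=\int\omega^2|Z|^2\dd p',\qquad
 \mathsf E(Z)=\int\omega^2|Z(t,x')|_0^2\dd x'.
\]
We omit the indices $a,p$ when they are clear. The window norm with
$|\cdot|_{-1}$ in place of $|\cdot|_1$ is written $\|\cdot\|_*$.

\begin{lemma}\label{lem:energy}
If $Z_t+A(0)Z_x+LZ=H$, then, with constants independent of $a$,
\begin{align}
 \mathsf E(Z)+\|Z^\perp\|^2&\lesssim a\|Z\|^2+\|Z\|\|H\|_*,\label{eq:en1}\\
 \|Z_x\|^2&\lesssim\mathsf E(Z)+\mathsf E(Z_x)+\|Z^\perp\|^2+\|Z_x^\perp\|^2
 +a\|Z\|^2+\|H\|_*^2.\label{eq:en2}
\end{align}
If the window is cut off at $t'=0$, one adds
$\int\omega^2(|Z|_0^2+|Z_x|_0^2)(0,x')\dd x'$ on the right.
\end{lemma}

\begin{proof}
Multiplication by $\omega^2Z$ gives \eqref{eq:en1}. This step does not use
axial symmetry. For \eqref{eq:en2} we use a compensator as in \cite{SK}. Let
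$A=A(0)$ and $\beta_{ij}=\ip{(Ae_i)^\perp}{(Ae_j)^\perp}$. Define
\[
 K=\pi A(I-\pi)-(I-\pi)A\pi+K_0,\qquad
 \ip{K_0e_j}{e_i}=\frac{2\beta_{ij}}{\lambda_i-\lambda_j}\quad(i\ne j),
\]
where $K_0$ acts on $N$ and has zero diagonal. The operator $K$ is skew and
involves only Hermite functions of degree at most three. For
$h=\sum h_je_j$ we have $\ip{KAh}{h}=\sum\beta_{jj}h_j^2$. Hence
$\ip{KAh}{h}\geq c|h|^2-C|h^\perp|^2$ for all $h\in X_M$. Apply $K$ to the
equation, multiply by $\omega^2Z_x$, and use
$2\ip{KZ_t}{Z_x}=\partial_t\ip{KZ}{Z_x}-\partial_x\ip{KZ}{Z_t}$. In the term
where $\partial_x$ falls on the weight, replace $Z_t$ by the equation.
\end{proof}

By linearity we may assume $\dn{Z(0)}\leq\delta_0$. Extend $U$ to $t<0$ as
$U_0+\chi_0(t)\sum_{k=1}^4t^k\partial_t^kU(0)/k!$, where the cutoff $\chi_0$
equals $1$ near $0$ and vanishes for $t\leq-1$. Extend $Z$ by $\chi_0$ times
its Taylor polynomial of degree four. Then $G=U_t+A(U)U_x-Q(U)$ is supported
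in $t\leq0$. The functions
\[
 Z_1=U_x,\qquad Z_2=U_t,\qquad Z_3=Z
\]
solve the linearized equation up to residuals $G_k$ supported in $t\leq0$.

By \eqref{eq:small}, the derivatives of order at most three of $Z_k$, $G_k$
and $G$ are bounded, for $t\leq0$ and $|x'-x|\leq1$, by a positive function of
$x$ with integral $O(\delta_0)$. Let $\gamma=a/4$, and let $i(x)$ be the
convolution of this function with $1/\cosh\gamma x$. Define
\[
 J=e^{-\gamma t}i(x),\qquad\Psi_0=(\|U_x\|^2+J^2)^{1/2},\qquad
 \Psi=\Psi_0+\|Z_3\|.
\]
In a window of rate $a$ or $a/2$ at a time $t\geq0$, the residuals, and the
parts of $Z_k$ at negative times, are $O(e^{-\gamma t}J)$.

We make the a priori assumptions
\begin{equation}\label{eq:apriori}
 \|U\|_{H^4(\mathcal C)}\leq\delta\ \text{ for all unit squares }
 \mathcal C\subset\{t\leq T\},\qquad
 \sup_{0\leq t\leq T}\int\Psi\dd x\leq\delta .
\end{equation}
The aim is to improve $\delta$ to $C\delta^2$. Let $\Omega=[0,T]\times\bbR$.

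\begin{lemma}\label{lem:window}
Let $Y=\sum y_kZ_k$ with $y\in\bbR^3$, and let $p\in\Omega$. In the windows of
rate $a$ and $a/2$,
\[
 \sum_{|\alpha|\leq3}\|\partial^\alpha Y^\perp\|
 +\sum_{1\leq|\alpha|\leq3}\|\partial^\alpha Y\|
 \leq C_*\sqrt a\,\|Y\|+C|y|e^{-\gamma t}J,
\]
where $C_*$ does not depend on $a$.
\end{lemma}

\begin{proof}
Let $n=\sum_{|\alpha|\leq3}\|\partial^\alpha Y\|$. Product estimates on unit
squares give
\[
 (\partial_t+A(U)\partial_x+L)\partial^\alpha Y=H_\alpha,\qquad
 \|H_\alpha\|_*\lesssim\delta n+|y|e^{-\gamma t}J .
\]
Multiply by $\omega^2A_0(U)\partial^\alpha Y$. As in \eqref{eq:en1}, and since
$\delta\leq a$, the quantity
$\mathsf E(\partial^\alpha Y)+\|\partial^\alpha Y^\perp\|^2$ is bounded by
$Can^2+C_a(|y|e^{-\gamma t}J)^2$. For $|\alpha|\leq2$, \eqref{eq:en2} gives
the same bound for $\|\partial^\alpha Y_x\|^2$; here
$(A(U)-A(0))\partial^\alpha Y_x$ is moved to the right side. The remaining
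terms $\pi\partial_t^kY$ are read off from the equation. Finally, $n$ is
bounded by a multiple of $\|Y\|$ plus the left side of the claim, and $a$ is
small.
\end{proof}

We record some consequences. Let $t'\leq t$ and $d=|p-p'|$. By Sobolev's
inequality,
\begin{equation}\label{eq:point}
 |Y(p')|+|\nabla Y(p')|\lesssim e^{ad}\big(\|Y\|+|y|e^{-\gamma t}J\big).
\end{equation}
Since $\pi U_t=-\pi A(U)U_x+\pi G$, the lemma gives $\|U_t\|\lesssim\Psi_0$.
Let $m=\pi U$. Coercivity gives $|U-\bar U(m)|\lesssim|Q(U)|_{-1}$, so
\begin{equation}\label{eq:osc}
 |U(p')-\bar U(m(p))|\lesssim(1+d)e^{ad}\Psi_0(p).
\end{equation}
Windows are translation invariant, so a derivative in $p$ falls on the
functions. Hence $|\nabla\Psi_0|\lesssim\Psi_0$ and
$|\nabla\Psi|\lesssim\Psi$. It follows that $\Psi\lesssim\delta$ and that
$\int\Psi\dd x\lesssim e^{Ct}\delta_0$. We choose $\delta_0$ so small that
\begin{equation}\label{eq:init}
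 \int(e^{-\gamma t}\Psi+J)\dd x\leq\delta^2e^{-\gamma t/2}
 \qquad(0\leq t\leq T).
\end{equation}
In particular the improvement holds for $t\leq1$, and we may assume $T\geq1$.

\subsection{Decomposition into waves}
Freeze a small $m\in N$. Put $\bar U=\bar U(m)$, $\bar A=A(\bar U)$ and
$\cL=\partial_t+\bar A\partial_x-Q'(\bar U)$.

\begin{lemma}\label{lem:eig}
For $j=1,2,3$ and small $z\in\mathbb C$ there are a functional $\ell_j(z,m)$,
bounded for $|\cdot|_{-1}$, and a number $\Lambda_j(z,m)$, such that
\[
 \ell_j\big(Q'(\bar U)-z\bar A+z\Lambda_j\big)=0,\quad \ell_j(0,0)=e_j,\quad
 \Lambda_j=\lambda_j-\mu_jz+O(|z|^2+|m|).
\]
They are analytic in $z$, smooth in $m$ and real for real $z$. All bounds are
uniform in $M$, and $1\lesssim\mu_j\lesssim1$.
\end{lemma}

\begin{proof}
Write $\ell=\ell^0+z\ell^1$ with $\ell^0\in N$, $\ell^1\perp N$ and
$\ip{\ell^0}{e_j}=1$. Since $\pi Q'=0$, the equation becomes
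$\ell^1Q'(\bar U)=\ell(\bar A-\Lambda)$. At $z=0$, $m=0$ it is solved by
$\ell^0=e_j$, $\Lambda=\lambda_j$ and $\ell^1=-L^{-1}(v_1e_j)^\perp$. The
linearization is triangular. It is uniformly invertible, because $\lambda_j$
is simple and $L$ is coercive. The implicit function theorem applies.
Differentiating in $z$ and testing with $e_j$ gives
$\mu_j=\ip{L^{-1}(v_1e_j)^\perp}{(v_1e_j)^\perp}$.
\end{proof}

We now fix $j$ and often omit it. For any function $Y$ the lemma gives
\begin{equation}\label{eq:ell}
 \ell\cL Y=(\partial_t+z\Lambda)\ell Y-(z-\partial_x)\ell\bar AY .
\end{equation}
Let $z$ run over a small circle $|z|=r$. If $\kappa$ is a small multiple of
$r^2$, then $\operatorname{Re}(z\Lambda)\geq\kappa$ wherever
$|\operatorname{Re}z|<\kappa$. So we can define
\[
 \mathcal A_zY=\begin{cases}
 (z-\partial_x)^{-1}\ell Y,&|\operatorname{Re}z|\geq\kappa,\\
 (\partial_t+z\Lambda)^{-1}\ell\bar AY,&|\operatorname{Re}z|<\kappa.
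 \end{cases}
\]
The first inverse is a convolution in $x$, and the second is a convolution
over the past in $t$.

We write $\cK$ for any convolution operator whose kernel, together with its
$m$-derivative, is dominated by a multiple of the following measure:
$e^{-\kappa|x|/2}\dd x$ on the $x$-axis plus $e^{-\kappa t/2}\dd t$ on the
positive $t$-axis. In both cases \eqref{eq:ell} yields
\begin{equation}\label{eq:bezout}
 \mathcal A_z(z-\partial_x)Y=\ell Y+\cK\cL Y,\qquad
 \mathcal A_z(\partial_t+z\Lambda)Y=\ell\bar AY+\cK\cL Y .
\end{equation}
Define the sequence
\[
 \Pi Y=\Big(\frac1{2\pi\mathrm i}\oint(z/r)^n\mathcal A_zY\dd z\Big)_{n\geq0}.
\]
It is real by conjugation symmetry. By Bessel's inequality, $\Pi$ is an
operator of type $\cK$ with values in $\ell^2$.

Let $(D\zeta)_n=r\zeta_{n+1}$, so that $|D|=r$. From now on $\Lambda$ denotes
the operator $\Lambda(D,m)$, defined by its power series. We take $r$ so small
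that $|\Lambda-\lambda_j|\leq1/8$. The terms $\ell Y$ and $\ell\bar AY$ in
\eqref{eq:bezout} are analytic in $z$. Cauchy's theorem therefore gives
\begin{equation}\label{eq:exact}
\begin{gathered}
 \Pi Y_x=D\Pi Y+\cK\cL Y,\qquad \Pi Y_t=-D\Lambda\Pi Y+\cK\cL Y,\\
 (\Pi Y)_0=\ell(0,m)Y+\cK Y_x+\cK\cL Y .
\end{gathered}
\end{equation}
For the last identity, divide the first identity of \eqref{eq:bezout} by $z$
before integrating.

When these operators are evaluated at $p$, we take $m=m(p)$. Let
$a\leq\kappa/8$. For $Y=\sum y_kZ_k$, the function $\cL Y$ is
$O\big((|U-\bar U|+|\nabla U|)(|Y|+|\nabla Y|)\big)$ plus the residual. So
\eqref{eq:point}, \eqref{eq:osc} and \eqref{eq:exact} give
\begin{equation}\label{eq:lin}
 |(\partial_x-D)(\Pi Y)|+|(\partial_t+D\Lambda)(\Pi Y)|
 \lesssim\Psi_0\|Y\|+|y|e^{-\gamma t}J .
\end{equation}

The quadratic error in \eqref{eq:lin} is not integrable in time, since it does
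not vanish on a shock profile. To measure the distance from such a profile,
let $s(p)$ be the second largest singular value of the map
$y\mapsto\sum y_kZ_k$, from $\bbR^3$ to the window space at $p$. Put
$\psi_0=\sum_j|\Pi_jU_x|$ and
\[
 B(p)=\int_\Omega e^{-|p-p'|}(\Psi_0-C_0\psi_0)_+(p')\dd p',\qquad
 R=\Psi(s+B+e^{-\gamma t})+J .
\]
The large constant $C_0$ is fixed in Section \ref{sec:close}. Lemma
\ref{lem:window} and the min-max formula give
$|\nabla s|\lesssim s+e^{-\gamma t}J$. Hence $|\nabla R|\lesssim R$. Since
$|\nabla\Psi_0|+|\nabla\psi_0|\lesssim\Psi_0$, we also have
\begin{equation}\label{eq:bad}
 \Psi_0\geq2C_0\psi_0\quad\Longrightarrow\quad\Psi_0\lesssim B .
\end{equation}

For $Y=Z_k$ define
\[
 h=\ip{Y}{U_x}/\Psi_0^2,\qquad Y^\circ=Y-hU_x,
\]
with the inner product of the window. In $Y^\circ$ the number $h=h(p)$ is
frozen. Differentiation gives
$\Psi_0^2\,\partial h=\ip{\partial Y^\circ}{U_x}
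+\ip{Y^\circ}{\partial U_x}-2hJ\partial J$. Therefore
\begin{equation}\label{eq:h}
 |h|\leq\|Y\|/\Psi_0,\qquad
 \Psi_0|\nabla h|\lesssim\|Y^\circ\|+(1+|h|)J .
\end{equation}
The number $h$ minimizes $\|Y-hU_x\|^2+h^2J^2$. Comparison with the orthogonal
projection gives
\begin{equation}\label{eq:wedge}
 \Psi_0\|Y^\circ\|\lesssim\|Y\wedge U_x\|+\|Y\|J\lesssim R .
\end{equation}
For $Y=U_t$ we write
\[
 \sigma=-h,\qquad W=Y^\circ=U_t+\sigma U_x,\qquad E=\|W\|+J .
\]
Thus $\sigma$ is the local wave speed. We have $|\sigma|\lesssim1$ and
$|\nabla\sigma|\lesssim E/\Psi_0$. Since
$\|U_t\wedge U_x\|\lesssim\Psi_0s$, we also have $E\lesssim s+J$.

\begin{lemma}\label{lem:waves}
For each $j$ there are operators $\tL(p)$ and $\tD(p)$ on $\ell^2$, and a
linear map $\tP_j$, with
\[
 |\tL-\Lambda|+|\tL_x|+|\tD-D|\lesssim\Psi_0,\qquad
 |\tP_jY-\Pi_jY|\lesssim\Psi_0\|Y\|,
\]
such that each $\zeta=\tP_jZ_k$ satisfies on $\Omega$
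\begin{equation}\label{eq:waves}
 |\zeta_t+(\tL\zeta)_x|+|\zeta_x-\tD\zeta|+\Psi_0|(\tL-\sigma)\zeta|
 \lesssim R .
\end{equation}
The map $\tP_j$ does not depend on $C_0$.
\end{lemma}

\begin{proof}
We first treat $\xi=\Pi U_x$, with the error
$R_0=\Psi_0(E+B+e^{-\gamma t})$.

\emph{Step 1: the flux.} In $\xi_t-(\Pi U_t)_x$ only the derivatives of
$\Pi$ through $m(p)$ remain. Substitute $U_t=W-\sigma U_x$. The terms with
$\sigma$ cancel, so
\begin{equation}\label{eq:curl}
 \xi_t-(\Pi U_t)_x=O(\Psi_0E).
\end{equation}
Next, $\cL(U-\bar U)=\mathcal R+G$, where
$\mathcal R=Q(U)-Q'(\bar U)(U-\bar U)-(A(U)-\bar A)U_x$. The first two
identities of \eqref{eq:exact}, applied to $U-\bar U$, give
\begin{equation}\label{eq:flux}
 \Pi U_t+\Lambda\xi=\Phi+\Phi_0,\qquad\Phi=\cK\mathcal R,\quad\Phi_0=\cK G .
\end{equation}
Here $|\Phi_0|+|\nabla\Phi_0|\lesssim e^{-\gamma t}J$. The remainder
$\mathcal R$ is quadratic. Its derivatives with respect to $U$, $U_x$ and $m$
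are $O(|U-\bar U|+|U_x|)$; for the last one we use
$Q'(\bar U)\bar U'=0$. Moreover, $\Phi$ depends on $p$ only through the
translates of $U$. So $\partial_t+\sigma\partial_x$ differentiates it in the
direction $W$. By \eqref{eq:point} and \eqref{eq:osc},
\begin{equation}\label{eq:Phi}
 |\Phi|+|\nabla\Phi|\lesssim\Psi_0^2,\qquad
 |(\partial_t+\sigma\partial_x)\Phi|\lesssim\Psi_0E .
\end{equation}

\emph{Step 2: removing the part carried by other families.} Let $\chi(\sigma)$
be smooth, equal to $0$ for $|\sigma-\lambda_j|\leq1/4$ and to $1$ for
$|\sigma-\lambda_j|\geq1/2$. Put
\[
 q=\chi(\sigma)(\Lambda-\sigma)^{-1}\Phi,\qquad\tx=\xi-q,\qquad
 \hat\Phi=(1-\chi)\Phi .
\]
The bounds \eqref{eq:Phi} hold for $q$ and $\hat\Phi$ as well. Hence
$q_t+(\sigma q)_x=O(\Psi_0E)$. By \eqref{eq:flux},
$\Pi U_t+\sigma q=-\Lambda\tx+\hat\Phi+\Phi_0$. Together with \eqref{eq:curl}
this gives
\begin{equation}\label{eq:tilde}
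 \tx_t+(\Lambda\tx-\hat\Phi)_x=O(R_0),\qquad
 \Pi W=(\sigma-\Lambda)\tx+\hat\Phi+\Phi_0 .
\end{equation}

\emph{Step 3: a dichotomy.} Let $c_1=1/(8C_0)$. We claim that
\begin{equation}\label{eq:dich}
 |\sigma-\lambda_j|\leq1/2\ \text{ and }\ |\tx|\leq c_1\Psi_0
 \quad\Longrightarrow\quad\Psi_0^2\lesssim R_0 .
\end{equation}
By \eqref{eq:bad} we may assume $\psi_0>\Psi_0/(2C_0)$. Since
$|\xi|\leq2c_1\Psi_0$, some other family $i$ has
$|\Pi_iU_x|\geq c_1\Psi_0$. For it, $|\sigma-\lambda_i|>3/4$. By
\eqref{eq:flux},
$\Pi_iW=(\sigma-\Lambda_i)\Pi_iU_x+O(\Psi_0^2+J)$. Thus $\Psi_0\lesssim E$,
which proves the claim.

\emph{Step 4: the operators.} Let $\vartheta$ be a smooth function of
$|\tx|/\Psi_0$, equal to $0$ below $c_1/2$ and to $1$ above $c_1$. Define
\[
 \tL\zeta=\Lambda\zeta-\vartheta\,\hat\Phi\,\ip{\tx}{\zeta}/|\tx|^2 .
\]
Then $|\tL-\Lambda|+|\tL_x|\lesssim\Psi_0$, and
$\tL\tx=\Lambda\tx-\vartheta\hat\Phi$. By \eqref{eq:dich},
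$(1-\vartheta)\hat\Phi$ and its $x$-derivative are $O(R_0)$. So
\eqref{eq:tilde} gives
\begin{equation}\label{eq:xi1}
 |\tx_t+(\tL\tx)_x|+\Psi_0|(\tL-\sigma)\tx|\lesssim R_0 .
\end{equation}

By \eqref{eq:lin}, $(\partial_x-D)\tx=O(\Psi_0^2+R_0)$. Where
$|\tx|\geq c_1\Psi_0$, we write the first part of this error as $(\tD-D)\tx$,
with $\tD-D$ of rank one and norm $O(\Psi_0)$. Elsewhere we put $\tD=D$. In
all cases
\begin{equation}\label{eq:xi2}
 |\tx_x-\tD\tx|\lesssim R_0 .
\end{equation}
Indeed, by \eqref{eq:dich} only the case $|\sigma-\lambda_j|>1/2$ remains to
be checked. There $\hat\Phi=0$ near $p$, so
$(\sigma-\Lambda)\tx=\Pi U_t+\sigma\xi-\Phi_0$ and $|\tx|\lesssim E$. Apply
$\partial_x-D$, and use \eqref{eq:lin} for $W$. This gives
\[
 (\sigma-\Lambda)(\partial_x-D)\tx=\sigma_xq+\Lambda_x\tx+O(R_0)=O(R_0).
\]

\emph{Step 5: general solutions.} Put $\tP Y=\Pi Y-hq$, which is linear in
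$Y$. For $Y=Z_k$ and $\zeta=\tP Y$ we have
\[
 \zeta=h\tx+\Pi Y^\circ,\qquad
 \partial\zeta=h\,\partial\tx+\partial(\Pi Y^\circ)-(\partial h)q,
\]
where $h$ is frozen in $\partial(\Pi Y^\circ)$. Insert this in
\eqref{eq:waves}. By \eqref{eq:xi1} and \eqref{eq:xi2}, the terms with $\tx$
are $O(|h|R_0)$. By \eqref{eq:lin}, those with $Y^\circ$ are
$O(\Psi_0\|Y^\circ\|+(1+|h|)e^{-\gamma t}J)$. By \eqref{eq:h},
$(\partial h)q=O(\Psi_0\|Y^\circ\|+\Psi J)$. All three are $O(R)$, by
\eqref{eq:h}, \eqref{eq:wedge}, $E\lesssim s+J$ and $J\lesssim e^{-\gamma t}$.
\end{proof}

\subsection{Interaction of waves}
The next lemma takes the place of the maximum principle. In it, $D$, $\tD$ and
$\tL$ act on the first factor of $\ell^2\otimes\mathfrak h$, where
$\mathfrak h$ is any real Hilbert space. Put $\hat\zeta=\zeta/|\zeta|$ and
$\cS(\zeta)=(|D\zeta|-\epsilon|\zeta|)_+$.

\begin{lemma}\label{lem:length}
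Fix $t$. Let $\zeta(x)\in\ell^2\otimes\mathfrak h$ be $C^1$ and integrable,
with
\[
 |\zeta_x-\tD\zeta|+\Psi_0|(\tL-\sigma)\zeta|\leq g,\qquad g\in L^1(\bbR).
\]
Then there is a function $\Delta\geq0$ such that, where $\zeta\ne0$,
\[
 \ip{\hat\zeta}{(\tL\zeta)_x}\geq\partial_x\ip{\hat\zeta}{\tL\zeta}+\Delta-Cg,
 \qquad\text{and}\qquad\int\cS(\zeta)\dd x\lesssim\int(\Delta+g)\dd x .
\]
\end{lemma}

\begin{proof}
Let $P$ be the projection orthogonal to $\zeta$. Put
\[
 k=\ip{\hat\zeta}{D\hat\zeta},\qquad w=PD\hat\zeta=(D-k)\hat\zeta,\qquad
 \nu=P\tL\hat\zeta .
\]
Since $|k|\leq r$, the power series of $\Lambda$ gives
$\Lambda(D)-\Lambda(k)=(-\mu_j+O(r))(D-k)$. Hence
$\nu=-\mu_jw+O(r|w|)+O(\Psi_0)$. For small $r$ this implies
\[
 |w|\lesssim|\nu|+\Psi_0,\qquad
 \ip{P\tD\hat\zeta}{\nu}\leq-|\nu|^2/(2\mu_j)+C\Psi_0|\nu| .
\]
Now $\ip{\hat\zeta_x}{\tL\zeta}=\ip{P\zeta_x}{\nu}$ and
$\Psi_0|\zeta||\nu|\leq\Psi_0|(\tL-\sigma)\zeta|\leq g$. The first claim
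follows, with $\Delta=|\zeta||\nu|^2/(2\mu_j)$.

For the second claim, note that
\[
 |\zeta|_x=k|\zeta|+O(\Psi_0|\zeta|+g),\qquad
 |k_x|\leq C_1\big(|\nu|+\Psi_0+g/|\zeta|\big).
\]
Let $k_+=(k-\epsilon/4-C_1\int_x^\infty\Psi_0)_+$. Where $k_+>0$ we have
$\partial_xk_+\geq-C_1(|\nu|+g/|\zeta|)$. Since $\delta\ll\epsilon$, we also
have $|\zeta|_x\geq\epsilon|\zeta|/8-Cg$ there. Therefore
\[
 0=\int(|\zeta|k_+^2)_x\dd x
 \geq\int\Big(\frac\epsilon8|\zeta|k_+^2-C|\zeta||\nu|k_+-Cg\Big)\dd x ,
\]
and so $\int|\zeta|k_+^2\lesssim\int(\Delta+g)$. Reversing $x$ gives the same
bound for $k_-=(-k-\epsilon/4-C_1\int_{-\infty}^x\Psi_0)_+$. Finally, as
$\int\Psi_0\leq\delta$,
\[
 |D\hat\zeta|\leq|k|+|w|\leq\epsilon+C_\epsilon(k_+^2+k_-^2+|\nu|^2).\qedhere
\]
\end{proof}

Let $\cE=\int_\Omega R\dd p$, which is finite. For $\zeta=\tP_jZ_k$, Lemmas
\ref{lem:waves} and \ref{lem:length} give
\begin{equation}\label{eq:transport}
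 |\zeta|_t+(\tilde\lambda|\zeta|)_x+\Delta\leq CR,\qquad
 \tilde\lambda=\ip{\hat\zeta}{\tL\hat\zeta},\quad
 |\tilde\lambda-\lambda_j|\leq1/4 .
\end{equation}
The functions $|\zeta|$ and $\tilde\lambda|\zeta|$ are locally Lipschitz, and
their derivatives vanish almost everywhere on $\{\zeta=0\}$. So we can
integrate \eqref{eq:transport}. With \eqref{eq:init} we get
\begin{equation}\label{eq:one}
 \sup_{t\leq T}\int|\zeta|\dd x+\int_\Omega\cS(\zeta)\dd p\lesssim\delta^2+\cE .
\end{equation}
From \eqref{eq:waves} we also obtain
\begin{equation}\label{eq:slow}
 |\nabla\zeta|\leq C_2\epsilon|\zeta|+C(\cS(\zeta)+R),
\end{equation}
where $C_2$ does not depend on $\epsilon$ or $C_0$, because $\delta$ is chosen
after them.

Let $\zeta^k=(\tP_jZ_k)_{j=1,2,3}$ and
\[
 \Theta^{kl}(p,p')=\zeta^k(p)\otimes\zeta^l(p')-\zeta^l(p)\otimes\zeta^k(p').
\]

\begin{lemma}\label{lem:inter}
For all $k,l$,
\[
 \int_\Omega\int_\Omega e^{-\gamma|p-p'|}|\Theta^{kl}(p,p')|\dd p\dd p'
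 \lesssim\delta^2+\delta\cE .
\]
\end{lemma}

\begin{proof}
By symmetry we may take $p=(t,x)$ and $p'=(t-t_0,x')$, with a lag
$t_0\in[0,T]$. The tensor $\Theta^{kl}$ has one block for each pair of
families.

\emph{Different families.} Let $u_i$ and $u_j$ be two of the functions
$|\zeta|$, belonging to families with $\lambda_i>\lambda_j$. Fix
$x_0\in\bbR$. By \eqref{eq:transport}, the time derivative of
$\iint_{x<x'+x_0}u_i(t,x)u_j(t-t_0,x')$ is at most
\[
 -\tfrac12\int u_i(t,x)u_j(t-t_0,x-x_0)\dd x
 +C\delta\int\big(R(t,x)+R(t-t_0,x)\big)\dd x .
\]
So the first integral, integrated in $t$, is $O(\delta^2+\delta\cE)$, uniformly
in $t_0$ and $x_0$. The case $\lambda_i<\lambda_j$ is symmetric. Integration
against $e^{-\gamma(t_0+|x_0|)}$ bounds these blocks.

\emph{The same family.} Let $\Theta\in\ell^2\otimes\ell^2$ be a diagonal
block, and let subscripts $1,2$ indicate the factor on which an operator acts.
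Put $g=R(p)\Psi(p')+\Psi(p)R(p')$. The operators in Lemma \ref{lem:waves} are
the same for all $Z_k$. Hence, at fixed lag,
\[
 \Theta_t+(\tL_1\Theta)_x+(\tL_2\Theta)_{x'}=O(g),
\]
and the hypothesis of Lemma \ref{lem:length} holds in each of the variables
$x$ and $x'$, with $Cg$. We apply that lemma in both variables and integrate
the resulting inequality for $|\Theta|$. Since $\iint|\Theta|\lesssim\delta^2$
at $t=t_0$, we get
\begin{equation}\label{eq:two}
 \int_{t_0}^T\!\iint\big(\cS_1(\Theta)+\cS_2(\Theta)+g\big)\dd x\dd x'\dd t
 \lesssim\delta^2+\delta\cE .
\end{equation}
As in \eqref{eq:slow},
$|\nabla_{p'}\Theta|\leq C_2\epsilon|\Theta|+C(\cS_2(\Theta)+g)$. Put
\[
 \mathcal W(t_0)=\int_{t_0}^T\!\iint e^{-\gamma|x-x'|}|\Theta|\dd x\dd x'\dd t .
\]
At lag zero, the scalar entry $\Theta_{00}$ vanishes for $x=x'$. Thus
\[
 \int e^{-\gamma|x-x'|}|\Theta_{00}|\dd x'
 \leq\gamma^{-1}\int e^{-\gamma|x-x'|}|\Theta_{x'}|\dd x' .
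\]
Also $|\Theta|\leq|\Theta_{00}|+(|D_1\Theta|+|D_2\Theta|)/r$. With
\eqref{eq:two} this gives
\[
 \mathcal W(0)\leq\epsilon\,(C_2/\gamma+2/r)\,\mathcal W(0)
 +C(\delta^2+\delta\cE).
\]
The first term is absorbed for small $\epsilon$. Differentiating in the lag
gives $\mathcal W'\leq C_2\epsilon\mathcal W+C(\delta^2+\delta\cE)$. Hence
$\mathcal W(t_0)\lesssim e^{\gamma t_0/2}(\delta^2+\delta\cE)$, and it remains
to integrate against $e^{-\gamma t_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}\label{sec:close}
We first recover $Y=\sum y_kZ_k$ from its waves. The functionals
$\ell_j(0,m)$ determine $\pi Y$. So the last identity in \eqref{eq:exact}
bounds $|Y(p')|$, for $p'\in\Omega$, by a multiple of
\[
 \sum_j|\tP_jY|+|Y^\perp|+|\cK Y_x|+|\cK\cL Y|+C\delta\|Y\|_{a,p'} .
\]
Take the norm in the window of rate $a/2$ at $p$. The operators $\cK$ are
bounded in this norm, uniformly in $a\leq\kappa/8$. The norm of
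$p'\mapsto\|Y\|_{a,p'}$ is at most $C_a\|Y\|_{a/2,p}$. Up to the residual,
$\cL Y=O(\delta(|Y|+|\nabla Y|))$. By Lemma \ref{lem:window}, all terms except
the first contribute at most $(C_r\sqrt a+C_a\delta)\|Y\|_{a/2,p}+C|y|J$. We
now fix $a$ small, and obtain
\begin{equation}\label{eq:recon}
 \Big\|\sum y_kZ_k\Big\|_{a/2,p}
 \lesssim\Big\|\mathbf 1_\Omega\sum y_k\zeta^k\Big\|_{a/2,p}+|y|J(p).
\end{equation}

Window norms can be replaced by weighted $L^1$ norms. Indeed,
$|\nabla\zeta^k|\lesssim|\zeta^k|+R$ and $|\nabla R|\lesssim R$. So the
supremum of $|\zeta^k|$ on a unit square in $\Omega$ is bounded by the
integral of $|\zeta^k|+R$ over that square. Consequently
\begin{equation}\label{eq:L1}
 \|Z_k\|_{a/2,p}\leq\int_\Omega e^{-a|p-p'|/2}
 \big(C_3|\zeta^k|+CR\big)\dd p'+CJ(p),
\end{equation}
where $C_3$ depends only on $r$ and $a$. The same argument applies to
$\Theta^{kl}$ on products of squares, with $R(p')\Psi(p'')+\Psi(p')R(p'')$ in
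place of $R$.

\emph{The term $\Psi s$.} By the min-max formula, \eqref{eq:recon} bounds the
singular values of $y\mapsto\sum y_kZ_k$ by those of
$y\mapsto\mathbf 1_\Omega\sum y_k\zeta^k$, up to $O(J)$. The latter are
$O(\delta)$. The product of the two largest of them is bounded by the norms of
the $\Theta^{kl}$ in the product window. Hence
\[
 \Psi s\lesssim\delta J+\sum_{k<l}\iint_{\Omega\times\Omega}
 e^{-a(|p-p'|+|p-p''|)/2}\big(|\Theta^{kl}(p',p'')|+R(p')\Psi(p'')\big)
 \dd p'\dd p'' .
\]
The integral of the weight over $p$ is $O(e^{-\gamma|p'-p''|})$. So Lemma
\ref{lem:inter} gives
\begin{equation}\label{eq:s}
 \int_\Omega\Psi s\dd p\lesssim\delta^2+\delta\cE .
\end{equation}

\emph{The term $\Psi B$.} Let $\cS^1=\sum_j\cS(\tP_jU_x)$. Integrate
\eqref{eq:slow} along the segment from $p$ to $p'$, with
$C_2\epsilon\leq a/8$:
\[
 |\zeta^1(p')|\leq e^{a|p-p'|/4}
 \Big(|\zeta^1(p)|+C\int_{[p,p']}(\cS^1+R)\Big).
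\]
Insert this in \eqref{eq:L1}, and use $|\zeta^1|\leq\psi_0+C\Psi_0^2$. We get
\[
 \Psi_0\leq C_0\psi_0+\varsigma*\big(\mathbf 1_\Omega(\cS^1+R)\big),
\]
where $\varsigma$ is a finite measure. The constant $C_0$ obtained here depends
only on $r$ and $a$, and it is the one we use in the definition of $B$. By
\eqref{eq:one}, $\int_\Omega B\lesssim\delta^2+\cE$. Therefore
\begin{equation}\label{eq:Bint}
 \int_\Omega\Psi B\dd p\lesssim\delta(\delta^2+\cE).
\end{equation}

\emph{Conclusion.} By \eqref{eq:init}, \eqref{eq:s} and \eqref{eq:Bint},
$\cE\lesssim\delta^2+\delta\cE$. So $\cE\lesssim\delta^2$. At each time,
$\int R\dd x\lesssim\delta^2$ by \eqref{eq:apriori} and \eqref{eq:init}. Now
\eqref{eq:one} and \eqref{eq:L1} give
\[
 \sup_{0\leq t\leq T}\int\Psi\dd x\lesssim\delta^2 .
\]
Since $U_t$ is integrable in $x$, the limit $U(t,-\infty)$ is constant in
time. Hence $|U|\lesssim\delta_0+\int|U_x|\dd x\lesssim\delta^2$. By Lemma
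\ref{lem:window}, $\|U\|_{H^4(\mathcal C)}\lesssim\delta^2$ as well. Both
assumptions in \eqref{eq:apriori} are thus improved. By continuity they hold
for all $T$, and $U$ is global. The estimate for $Z$ follows from
\eqref{eq:point} and linearity.\qed

\section{Regularity of the Boltzmann solution}\label{sec:reg}
This section proves Lemma \ref{lem:reg}, and $\delta$ is again the quantity in
\eqref{eq:data}. Fix $T$ and divide $[0,T]\times\bbR$ into unit squares. On
each square take the sum of the norms of $L^\infty_tH^1_x(|\cdot|_0)$ and
$L^2_tH^1_x(|\cdot|_1)$. Let $\cn Z$ be the sum of these norms over a
horizontal row of squares, maximized over the rows. Define $\cn Z_0$ in the
same way from $L^2_{t,x}(|\cdot|_1)$, and $\cn H_*$ from
$L^2_tH^1_x(|\cdot|_{-1})$.

Suppose $Z_t+v_1Z_x+LZ=H$. Use Lemma \ref{lem:energy} for $Z$ and $Z_x$, with
a fixed small rate, and sum over a row of windows. This gives
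\begin{equation}\label{eq:R}
 \cn Z\lesssim\cn{\pi Z}+\cn H_*+\cn{Z(0)},\qquad
 \cn Z\lesssim\cn Z_0+\cn H_*+\cn{Z(0)}.
\end{equation}
Here $\cn{Z(0)}$ is the sum of the $H^1_x(|\cdot|_0)$ norms over unit
intervals. The first inequality uses only \eqref{eq:en1} and holds without
symmetry. The second holds for axisymmetric $Z$. By \eqref{eq:facts},
$\cn{\Gamma(h,Z)}_*$ is bounded by a multiple of $\cn Z$ times the largest
norm of $h$ on a square.

Let $Z=f_x$ or $Z=f_t$. Both solve the linearized equation, so
$\cn Z\lesssim\delta$ by Theorem \ref{thm:stab}. Write
$Z^{j,\beta}=\partial_x^jb^\beta Z$, and let $1_i$ be the $i$-th unit
multi-index. By \eqref{eq:leibniz},
\begin{align*}
 (\partial_t+v_1\partial_x+L)Z^{j,\beta}={}&-\beta_1Z^{j+1,\beta-1_1}
 +2\sum_{\beta'\ne0}\binom\beta{\beta'}
 \Gamma(b^{\beta'}\phi,Z^{j,\beta-\beta'})\\
 &+2\sum_{j',\beta'}\binom j{j'}\binom\beta{\beta'}
 \Gamma(f^{j',\beta'},Z^{j-j',\beta-\beta'}).
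\end{align*}
Each $\cn{Z^{j,\beta}}$ is finite for finite $T$, by \eqref{eq:R} and
induction, first on $j+|\beta|$ and then on $|\beta|$.

For small $\eta>0$ introduce the weights
\[
 w_{j,\beta}=\frac{\eta^{j+2|\beta|}}{(j+|\beta|)!\,\beta!}.
\]
They satisfy
\[
 \beta_1w_{j,\beta}=\eta\,w_{j+1,\beta-1_1},\qquad
 \binom j{j'}\binom\beta{\beta'}w_{j,\beta}
 \leq w_{j',\beta'}\,w_{j-j',\beta-\beta'} .
\]
Raising any index by one multiplies the weight by at most $\eta$. Let $y_n$ be
the sum of $w_{j,\beta}\cn{Z^{j,\beta}}$ over $j+|\beta|\leq n$ and over both
choices of $Z$.

If $\beta_i>0$, we use the first inequality in \eqref{eq:R}, with
$\cn{\pi Z^{j,\beta}}\lesssim\cn{Z^{j,\beta-1_i}}$. If $\beta=0$ and $j>0$, we
use the second, with $\cn{Z^{j,0}}_0\leq\cn{Z^{j-1,0}}$. After multiplication
by the weights and summation, these terms contribute $O(\eta y_n)$. So do the
first two terms on the right of the equation, because
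$\sum_{\beta\ne0}w_{0,\beta}|b^\beta\phi|_1\lesssim\eta$. The initial values
contribute $O(\delta)$ by \eqref{eq:data}. Here the finitely many extra
derivatives, and the factor $v_1$ in $f_t(0)$, are paid for by the powers of
$\eta$.

In the last term, integration from $x=-\infty$ bounds $f^{j',\beta'}$ on each
square by a multiple of $\cn{(f_x)^{j',\beta'}}$ plus the contribution of
$\bar f(m_-)$. In each product, either $f$ carries fewer than $n$ derivatives
or $Z$ carries none. Altogether,
\[
 y_n\leq C\delta+C(\eta+|m_-|+y_{n-1}+y_0)\,y_n,\qquad y_0\leq C\delta,
\]
with $C$ independent of $n$, $\eta$ and $T$. Fix $\eta$ with $C\eta\leq1/4$,
and then take $\delta_*$ small. Induction gives $y_n\leq2C\delta$ for all $n$.
Since $1/w_{j,\beta}\leq C_j^{|\beta|+1}(|\beta|!)^2$, this proves the lemma
for $h=f_x$.

It remains to treat $g=f-\bar f(m)$, with $m=\pi f$. Its $x$-derivatives of
positive order are covered by the bounds on $f_x$ and $\bar f$. For $g$ itself
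we use the identity
\[
 Lg=\Gamma(f+\bar f(m),g)-f_t-v_1f_x,\qquad\pi g=0 .
\]
Let $|h|_\eta=\sum_\beta w_{0,\beta}|b^\beta h|_1$, with $\eta$ decreased once
more to pay for the velocity weights. We already know that
$|f|_\eta+|\bar f(m)|_\eta\lesssim\delta_*$ and
$\int|f_t+v_1f_x|_\eta\dd x\lesssim\delta$. Apply $b^\beta$ to the identity
and use $|h|_1\lesssim|Lh|_{-1}+|\pi h|_0$. Summing as above gives, at each
point,
\[
 |g|_\eta\lesssim|f_t+v_1f_x|_\eta+(\eta+\delta_*)|g|_\eta .
\]
Hence $\int|g|_\eta\dd x\lesssim\delta$, and Lemma \ref{lem:reg} is
proved.\qed

\section{Concluding remarks}\label{sec:end}
For planar flows of small variation, the moment method converges to the
Boltzmann equation faster than any power of the order. One rate holds from the
kinetic regime to the Euler limit, through any number of shock interactions.
For the regularized systems, the choice $M\sim\delta^{-1/k_0}$ gives an error
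which is exponentially small in a power of $1/\delta$. It stays so, pointwise,
for exponentially many collision times.

Theorem \ref{thm:HME} does not assert that the regularized systems converge as
$M\to\infty$ for fixed data. Only the fixed frame gives this. Strong shocks,
such as the density ratio $7$ used in \cite{CFL1}, are not covered. Neither is
the BGK operator used there, because our windows need a collision frequency
which grows like $|v|$. We do not claim that the exponent $1/4$ or the linear
growth in time is optimal.

\end{document}
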